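\documentclass[a4paper,11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dG}{d\Gamma}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\ren}{\mathrm{ren}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}
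\title{Derivation of the Hartree--Fock Dynamics of the Dilute Fermi Gas through Renormalized Excitation Operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the time evolution of a three-dimensional gas of fermions with spin at low density $\rho$, interacting through a repulsive short-range potential with scattering length $\fa$. We prove that approximate Slater determinants follow the time-dependent Hartree--Fock equation with contact interaction $8\pi\fa\,\delta$. The result covers the time scale $(\fa\rho)^{-1}$, on which the interaction changes the state at leading order, and it holds in the thermodynamic limit. The proof extends to fermions the method of renormalized excitation operators that Brennecke and Kroschinsky developed for Bose--Einstein condensates.
\end{abstract}

\section{Introduction and Main Result}\label{sec:intro}

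A dilute quantum gas is expected to feel its interaction only through the scattering length, both in and out of equilibrium. This paper concerns the non-equilibrium statement for fermions. We consider $N$ fermions with $\nu\ge2$ spin states in $\Lambda=(\R/L\mathbb Z)^3$, $L\ge1$, or in $\Lambda=\R^3$, which we denote by $L=\infty$. With $\fh=L^2(\Lambda;\mathbb C^\nu)$, the Hamiltonian acts on $\bigwedge^N\fh$ as
\begin{equation}\label{eq:H}
H=\sum_{j=1}^N-\Delta_{x_j}+\cV,\qquad \cV=\sum_{i<j}V_\eps(x_i-x_j),\qquad V_\eps=\eps^{-2}V(\cdot/\eps).
\end{equation}
The potential $V\in L^2(\R^3)$ is non-negative, radial and compactly supported. On the torus, functions on $\R^3$ are periodized. The scattering length $\fa$ of $V$ is given by
\begin{equation}\label{eq:scat}
8\pi\fa=\int_{\R^3}Vf,\qquad -2\Delta f+Vf=0,\qquad \lim_{|x|\to\infty}f(x)=1,
\end{equation}
and $V_\eps$ has scattering length $\eps\fa$. Our states have momenta and density of order one, so that $\eps$ is the diluteness parameter. After a dilation, \eqref{eq:H} describes a gas with the fixed potential $V$ at density $\rho\sim\eps^3$, and times $t\sim\eps^{-1}$ become times of order $(\fa\rho)^{-1}$.

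The equilibrium theory of \eqref{eq:H} is well developed. For $\nu=2$, Lieb, Seiringer and Solovej \cite{LSS} proved that the interaction raises the ground state energy density by $8\pi\fa\eps\rho_\uparrow\rho_\downarrow+o(\eps)$. The pressure was treated in \cite{Sei}, a proof based on Bogoliubov theory was given in \cite{FGHP}, and the next order, predicted by Huang and Yang, was established in \cite{GHNS1,GHNS2}. See also \cite{BGLL} for observables in low energy states.

These results suggest an evolution equation. For an operator $\gamma$ on $\fh$, let $\varrho_\gamma(x)=\gamma(x,x)\in\mathbb C^{\nu\times\nu}$ be its matrix-valued density. The Hartree--Fock equation with contact interaction is
\begin{equation}\label{eq:HF}
i\partial_t\omega_t=[-\Delta+U_{\omega_t},\omega_t],\qquad U_\gamma(x)=8\pi\fa\eps\big(\tr_{\mathbb C^\nu}\varrho_\gamma(x)-\varrho_\gamma(x)\big).
\end{equation}
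It is the fermionic counterpart of the time-dependent Gross--Pitaevskii equation. Its exchange term is the standard explanation of spin rotation in dilute gases \cite{LL}. For a projection of rank $N$, \eqref{eq:HF} is a system of $N$ cubic Schr\"odinger equations for the orbitals. The conserved energy $\tr(-\Delta\omega)+\frac12\tr U_\omega\omega$ has a non-negative interaction part, so $H^2$ orbitals have a unique global $H^2$ evolution by the usual subcritical theory \cite{Caz,Bou}.

For bosons, the corresponding derivation goes back to Erd\H os, Schlein and Yau \cite{ESY}, with quantitative versions in \cite{P,BS,BK}. For fermions, Hartree and Hartree--Fock equations have been derived in the semiclassical mean-field regime \cite{EESY,BPS,CLS}, for weak long-range forces in large volumes \cite{PP}, for extended gases at high density \cite{FPS}, and for dense, strongly interacting systems \cite{HMP}. Weakly interacting lattice fermions on the kinetic time scale are studied in \cite{MNST}. In all these regimes the potential itself appears in the effective description, and two-body scattering does not have to be resummed. To our knowledge, no derivation of \eqref{eq:HF} from the dynamics of a dilute Fermi gas has been given. Our main result provides one.

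\begin{theorem}\label{thm:main}
Let $V\in L^2(\R^3)$ be non-negative, radial and compactly supported, and let $k_F>0$. There is a constant $C$, depending only on $V$, $k_F$ and $\nu$, such that the following holds for all $0<\eps\le1$, $1\le L\le\infty$ and $N\ge2$.

Let $\omega_0$ be an orthogonal projection of rank $N$ with $\omega_0\le\mathbf 1(|\nabla|\le k_F)$, and let $\omega_t$ solve \eqref{eq:HF}. Let $\Psi\in\bigwedge^N\fh$ be normalized with finite energy, let $\gamma_t$ be the one-particle density of $\Psi_t=e^{-iHt}\Psi$, normalized by $\tr\gamma_t=N$, and set
\begin{equation}\label{eq:delta}
\delta=\frac1N\Big(\tr\big[(1-\omega_0)(1-\Delta)(1-\omega_0)\gamma_0\big]+\la\Psi,\cV\Psi\ra\Big).
\end{equation}
Then, for all $t\in\R$,
\begin{equation}\label{eq:main}
\frac1N\tr(1-\omega_t)\gamma_t\le C\big(\delta+\eps^{1/3}+L^{-1}\big)e^{C\eps|t|}.
\end{equation}
\end{theorem}

\noindent\textbf{Remarks:}
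\begin{enumerate}[1)]
\item The bound gives convergence in trace norm. Indeed, a block decomposition with respect to $\omega_t$ shows that $\|\gamma_t-\omega_t\|_{\tr}\le4(N\tr(1-\omega_t)\gamma_t)^{1/2}$. Since $C$ does not depend on $N$ or $L$, the thermodynamic limit can be taken before $\eps\to0$. The approximation then holds up to times $c\,\eps^{-1}\log(1/(\eps+\delta))$.

\item If $\Psi$ is the Slater determinant of $\omega_0$, then $\delta\le C\eps$. More generally, $\delta=o(1)$ whenever $\tr(1-\omega_0)\gamma_0=o(N)$ and $\la\Psi,H\Psi\ra\le\tr(-\Delta\omega_0)+o(N)$; this follows from \eqref{eq:E} below. We assume neither short-scale correlations nor a semiclassical structure of the data, and $V$ need not be small.

\item The interaction acts at leading order when $t\sim\eps^{-1}$. For an example, let $\nu=2$ and $L<\infty$. Occupy each momentum with $|k|\le k_F$ and $\pm k_1>0$ once, with spinor $(\cos\frac\pi8,\pm\sin\frac\pi8)$, and put $\rho=N/L^3$. Then $U_{\omega_t}=8\pi\fa\eps\rho\operatorname{diag}(\sin^2\frac\pi8,\cos^2\frac\pi8)$ for all $t$, and
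\[
N^{-1}\tr(1-\omega_0)\omega_t=\tfrac12\sin^2(\Omega t/2),\qquad \Omega=8\pi\fa\eps\rho/\sqrt2 .
\]
This state is stationary under the free evolution. Theorem \ref{thm:main} thus proves that the spins of the interacting gas precess with frequency $\Omega$. For $V\ne0$, \eqref{eq:main} is false if $8\pi\fa$ is replaced by $0$ or by the Born approximation $\int V$.

\item We do not claim that the exponent $1/3$ is optimal; a heuristic count of collisions suggests the exponent $1$. Hard cores and thermal initial states are not treated here.
\end{enumerate}

Section \ref{sec:outline} explains the strategy and reduces Theorem \ref{thm:main} to two propositions. The main one, Proposition \ref{prop:main}, is proved in Section \ref{sec:ren}. Appendix \ref{app:dyn} treats the effective equations, Appendix \ref{app:fock} contains the Fock space estimates, and Appendix \ref{app:scat} contains the bounds on the scattering solution.

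\section{Outline of Strategy and Proof of Theorem \ref{thm:main}}\label{sec:outline}

Our starting point is the idea of Brennecke and Kroschinsky \cite{BK}, which builds on \cite{BS,Br}. Instead of removing correlations from the state by a unitary transformation, one adds explicit correlation terms to the number and energy of excitations. Gronwall's lemma is then applied directly along the Schr\"odinger evolution. A corrected counting functional already appears in \cite{P}, and the method of \cite{BK} has recently been applied to almost-bosonic anyons \cite{LT}.

We may assume that $t\ge0$, that $\eps$ is small and that $\delta\le1$. We write $\la\cdot\ra$ for the expectation in $\Psi_t$, and we set
\[
T=1-\Delta,\qquad \tau=\eps^{-1/3},\qquad \eta=\eps^{1/3}+L^{-1},\qquad K_0=k_F+3,\qquad \Pi=\mathbf 1(|\nabla|\le K_0).
\]
An operator $B$ is \emph{$K$-limited} if $B=\mathbf 1(|\nabla|\le K)B\mathbf 1(|\nabla|\le K)$. Fix a radial $\chi\in C_c^\infty(\R^3;[0,1])$ with $\chi(k)=1$ for $|k|\le1$ and $\chi(k)=0$ for $|k|\ge2$. We put $\chi_K=\chi(-i\nabla/K)$ and write $\check B$ for the convolution kernel of a Fourier multiplier $B$.

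We let $\dG(B)=\sum_jB_j$ and $\dG_2(M)=\sum_{i\ne j}M_{ij}$. Inside $\dG_2$, a function $F$ on $\Lambda$ acts as multiplication by $F(x_1-x_2)$. In second quantization, $x$ includes the spin and $\int dx$ includes the spin sum. With the fermionic fields $a_x$, we define $a_x[B]=\int dy\,B(x,y)a_y$, its adjoint $a^*_x[B]$, and
\[
\cQ(F,G,B)=\dG_2\big(F(G\otimes B)\big)=\int dxdy\,F(x-y)\,a_x^*a_y^*a_y[B]a_x[G].
\]

\medskip\noindent\emph{The reference state.} We have no pointwise bounds on $\omega_t$ that are uniform in $N$ for $t\sim\eps^{-1}$. We therefore compare both $\gamma_t$ and $\omega_t$ with the solution $p=p_t$ of
\begin{equation}\label{eq:ref}
i\partial_tp=[T+\Pi u\Pi,p],\qquad u=\check\chi_{1/\tau}*U_{p},\qquad p_0=\omega_0 .
\end{equation}
This is an ordinary differential equation on the $K_0$-limited trace class operators. Its solution is unitarily equivalent to $\omega_0$, hence global, and it is a $K_0$-limited projection of rank $N$. We put $q=1-p$.

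\medskip\noindent\emph{The excitation energy.} Let $\cN=\dG(q)$ and
\begin{equation}\label{eq:E}
\cE=\dG(qTq)+\cV=H+N-\dG(A),\qquad A=T-qTq=pT+Tp-pTp .
\end{equation}
The operator $A$ is $K_0$-limited, with $\|A\|\le C$ and $[A,p]=[T,p]$. Set $\sE=\sE(t)=\la\cE\ra$, so that $\sE(0)=\delta N$. By energy conservation, and because $p$ is $K_0$-limited,
\begin{equation}\label{eq:apriori}
\la\dG(T)\ra\le CN,\qquad \la\cN+\cV\ra\le\sE,\qquad \la\dG(\mathbf 1(|\nabla|\ge K))\ra\le K^{-2}\sE\quad(K>K_0).
\end{equation}
For a time-dependent one-body operator, let $B^\bullet=\partial_tB+i[T,B]$. Since $H$ is conserved,
\begin{equation}\label{eq:dE}
\partial_t\sE=-\tr A^\bullet\gamma_t+2\operatorname{Im}\la\cQ(V_\eps,A,1)\ra .
\end{equation}
Commutators with $H$ are understood as forms on $H^1$. All operators to which they are applied preserve this space.

Cauchy--Schwarz bounds the last term in \eqref{eq:dE} only by $C\eps^{1/2}(N\sE)^{1/2}$, whereas we need $C\eps\sE+o(\eps)N$. We repair this with two corrections.

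The first correction, $\cY$, encodes the scattering equation and replaces $V_\eps$ by a contact interaction of strength $8\pi\fa\eps$. To leading order it is $\cQ(1-f(\cdot/\eps),A,1)$, the analogue of the correction in \cite{BK}. However, its range must be adapted to the momentum of the second particle.

The second correction, $\cZ$, is needed because the gas is extended. The creation of two particles and two holes still contributes $\eps(N\sE)^{1/2}$, which is too large on the time scale $\eps^{-1}$. The operator $\cZ$ replaces this term by its average along the free evolution over a time $\tau$, as in a normal form argument. The average is small by dispersion.

The renormalized excitation energy is
\begin{equation}\label{eq:Eren}
\cE_\ren=\cE+(\cY+\cY^*)-i(\cZ-\cZ^*),
\end{equation}
with $\cY$ and $\cZ$ constructed in Lemmas \ref{lm:contact} and \ref{lm:average}. In the next two statements, $r$ is the function from Lemma \ref{lm:ref}. It satisfies
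\begin{equation}\label{eq:r}
r(t)\ge\eta,\qquad \eps\int_0^tr(s)\,ds\le C\eta(1+\eps t)^3 .
\end{equation}

\begin{prop}\label{prop:main}
For all $t\ge0$,
\[
|\la\cE_\ren-\cE\ra|\le C\eps^{2/3}N,\qquad \partial_t\la\cE_\ren\ra\le C\eps\big(\la\cE\ra+r(t)N\big).
\]
\end{prop}

\begin{prop}\label{prop:HF}
The quantity $\sE_{\mathrm{HF}}=\tr(qTq\,\omega_t)+\frac12\tr U_{\omega_t}\omega_t$ satisfies
\[
\partial_t\sE_{\mathrm{HF}}\le C\eps\big(\sE_{\mathrm{HF}}+r(t)N\big).
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Integrating Proposition \ref{prop:main} and using \eqref{eq:r}, we get
\[
\sE(t)\le\delta N+C\eta(1+\eps t)^3N+C\eps\int_0^t\sE(s)\,ds .
\]
By Gronwall's lemma, $\tr q\gamma_t\le\sE(t)\le C(\delta+\eta)Ne^{C\eps t}$. Since $\varrho_{\omega_0}$ is bounded, $\sE_{\mathrm{HF}}(0)\le C\eps N$. Proposition \ref{prop:HF} therefore gives $\tr q\omega_t\le C\eta Ne^{C\eps t}$ in the same way. Finally, $0\le\gamma_t\le1$ and $\|p-\omega_t\|_\HS^2=2\tr q\omega_t$ imply
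\[
\tr(1-\omega_t)\gamma_t=\big\|(q+p-\omega_t)\gamma_t^{1/2}\big\|_\HS^2\le2\tr q\gamma_t+4\tr q\omega_t .\qedhere
\]
\end{proof}

\section{Renormalized Excitation Energy and Proof of Prop.\ \ref{prop:main}}\label{sec:ren}

We work with two-body operators of the form
\begin{equation}\label{eq:legs}
\begin{split}
M&=(B_1\otimes B_2)^*F(B_4\otimes B_3),\\
\dG_2(M)&=\int dxdy\,F(x-y)\,a_x^*[B_1]a_y^*[B_2]a_y[B_3]a_x[B_4],
\end{split}
\end{equation}
and we call $B_1,\dots,B_4$ the legs of $M$. The necessary operator bounds are collected in Appendix \ref{app:fock}. They rest on the Pauli principle, by which a field with bounded momentum is a bounded operator.

The letters $J,K,P,\lambda$ denote powers of two. We fix $P\ge16K_0$, independent of $\eps$. For $J\ge K\ge P$, a \emph{triple of type $(J,K)$} consists of:
\begin{itemize}
\item a function $F\in L^1(\Lambda)$ with $\hat F$ supported in $\{J/2\le|k|\le2J\}$;
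\item a $C^1$ family $G=G_t$ of $K_0$-limited operators;
\item a Fourier multiplier $B$, supported in $\{|k|\le2P\}$ if $K=P$ and in $\{K/2\le|k|\le2K\}$ if $K>P$.
\end{itemize}
Its \emph{size} is $\mathsf s=\|F\|_1\|\check B\|_1\sup_t(\|G\|+\eps^{-1}\|G^\bullet\|)$. The first lemma shows that, for $J\gg K$, the combination that occurs in the scattering equation is a time derivative up to small errors.

\begin{lemma}\label{lm:offshell}
There is a constant $\lambda\ge4$ with the following property. Let $(F,G,B)$ be a triple of type $(J,K)$ and size $\mathsf s$, with $J\ge\lambda K$, and put $g=(-2\Delta)^{-1}F$. Then there is an operator $\cY_{J,K}$ such that $|\la\cY_{J,K}\ra|\le C\mathsf sJ^{-1/2}N$ and
\[
\big|\la\cQ(F+V_\eps g,G,B)\ra+i\partial_t\la\cY_{J,K}\ra\big|\le C\mathsf s\big(\eps^{1/2}K^{3/5}(N\sE)^{1/2}+\eps J^{-1/2}N\big).
\]
\end{lemma}

\begin{proof}
By homogeneity, we may take each of the three factors in $\mathsf s$ equal to one. Bernstein's inequalities give
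\begin{equation}\label{eq:bern}
\|g\|_1\le CJ^{-2},\quad \|\nabla g\|_1\le CJ^{-1},\quad \|g\|_2\le CJ^{-1/2},\quad \|g\|_\infty\le CJ .
\end{equation}
Let $M=g(G\otimes B)$ and $\cX=\dG_2(M)$. Both outgoing momenta of $M$ are at most $4J$. Hence $M$ has the form \eqref{eq:legs} with legs $(\Theta,\Theta,B,G)$, where $\Theta=\chi_{4J}$. By \eqref{eq:holder},
\begin{equation}\label{eq:Xsize}
|\la\cX\ra|\le CJ^{-1/2}N,\qquad |\la\cQ(g,G^\bullet,B)\ra|\le C\eps J^{-1/2}N .
\end{equation}

\emph{Step 1: the commutator with $\cV$.} We claim that
\begin{equation}\label{eq:commV}
\big|\la[\cV,\cX]-\cQ(V_\eps g,G,B)\ra\big|\le C\eps^{1/2}K^{3/5}(N\sE)^{1/2}.
\end{equation}
We apply Lemma \ref{lm:comm} a). The term $\dG_2(V_\eps M)$ is $\cQ(V_\eps g,G,B)$. The term $\dG_2(MV_\eps)$ obeys the required bound by Lemma \ref{lm:comm} b) and \eqref{eq:bern}. It remains to show that $I_j^2\le C\eps K^{6/5}N$ for $j=1,\dots,4$.

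For $j=1,2$, the cubic operator $\cC^{(j)}$ contains the fields $a^*[\Theta]$, $a[G]$ and $a[B]$. We bound the first two in norm, by $CJ^{3/2}$ and $C$. The remaining weight is a convolution of $|g|$ and $|\check\Theta|$, or just $|\check\Theta|\,\|g\|_1$, and has $L^1$ norm at most $CJ^{-2}$. Cauchy--Schwarz and \eqref{eq:pair}, applied to $a_y[B]a_z$, give
\[
I_1^2+I_2^2\le CJ^3J^{-4}\eps KN\le C\eps N .
\]
For $j=3$, the fields are $a^*[G]$, $a[\Theta]$ and $a[\Theta]$, and the weight is built from $|g|$ and $|\check B|$. We bound the first two fields in norm and apply \eqref{eq:pair} to the third together with $a_z$. This gives $I_3^2\le CJ^3J^{-4}\eps JN=C\eps N$.

For $j=4$, the kernel of $G$ need not be integrable, and we argue differently. Here
\[
\cC_{x'}:=\cC^{(4)}_{x'}=\int dx\,\overline{G(x,x')}\,O_x,\qquad O_x=\int dy\,\overline{g(x-y)}\,a_y^*[B]a_y[\Theta]a_x[\Theta].
\]
For $R\ge1$ we decompose
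\[
\cC_{x'}a_z=\cC_{x'}a_z[1-\chi_R]-a_z[\chi_R]\,\cC_{x'}+\{\cC_{x'},a_z[\chi_R]\}.
\]
By \eqref{eq:Cnorm}, $\|\cC_{x'}\|\le C\|g\|_1J^3\le CJ$. By \eqref{eq:apriori}, the first term therefore contributes at most $C\eps J^2R^{-2}N$ to $I_4^2$.

For the second term we use $\|a_z[\chi_R]\|\le CR^{3/2}$. By $\|G\|\le1$ and \eqref{eq:pair},
\[
\int dx'\,\|\cC_{x'}\Psi_t\|^2\le\int dx\,\|O_x\Psi_t\|^2\le C\|g\|_1^2K^3JN .
\]
Its contribution is thus at most $C\eps R^3K^3J^{-3}N$.

The third term equals
\[
\int dxdy\,\overline{G(x,x')}\;\overline{g(x-y)}\,(\chi_RB^*)(z,y)\,a_y[\Theta]a_x[\Theta].
\]
We have $|G(x,x')|\le C$, and the convolution kernel of $\chi_RB^*$ has bounded $L^1$ norm. By \eqref{eq:pair}, this term contributes at most $C\eps\|g\|_1^2JN\le C\eps N$. The choice $R=JK^{-3/5}$ proves \eqref{eq:commV}.

\emph{Step 2: iteration.} We have $[T\otimes1+1\otimes T,g]=F-2\nabla g\cdot(\nabla_1-\nabla_2)$. Together with \eqref{eq:Xsize} and \eqref{eq:commV}, this yields
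\begin{equation}\label{eq:onestep}
-i\partial_t\la\cX\ra=\la\cQ(F+V_\eps g,G,B)\ra+\sum\la\cQ(F',G',B')\ra+\text{error},
\end{equation}
with an error bounded as in the statement of the lemma. The sum runs over the six triples
\[
(-2\partial_lg,\ \partial_lG,\ B),\qquad (2\partial_lg,\ G,\ \partial_lB),\qquad l=1,2,3,
\]
where $\partial_lG$ and $\partial_lB$ are operator products. We call them the children of $(F,G,B)$. They are again of type $(J,K)$, and their sizes add up to at most $C_1(K/J)\mathsf s$, with $C_1$ independent of $\lambda$. We choose $\lambda\ge\max(4,2C_1)$ and define
\[
\cY_{J,K}=\sum_{n\ge0}(-1)^n\sum_{\text{$n$-th generation}}\cQ\big((-2\Delta)^{-1}F',G',B'\big).
\]
The series and its time derivative converge geometrically, and \eqref{eq:Xsize} gives the bound on $\la\cY_{J,K}\ra$.

When we sum \eqref{eq:onestep} over all generations, the terms $\cQ(F',G',B')$ with $n\ge1$ cancel. The terms $\cQ(V_\eps g',G',B')$ with $n\ge1$ remain, where $g'=(-2\Delta)^{-1}F'$. By \eqref{eq:apriori} we have $\la\dG(B'^*B')\ra\le C\|\check B'\|_1^2K^{-2}N$. So \eqref{eq:Vbound} and \eqref{eq:bern} bound each of these terms by its size times $C\eps^{1/2}JK^{-1}(N\sE)^{1/2}$. Their sizes add up to at most $C(K/J)\mathsf s$, which completes the proof.
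\end{proof}

From now on $\lambda$ is fixed, and we set
\[
W=8\pi\fa\eps\,\check\chi_{\lambda P},\qquad\text{so that}\quad \|W\|_1+\|W\|_2\le C\eps .
\]
On momentum transfers $|k|\le\lambda P$, this potential coincides with the contact interaction.

\begin{lemma}\label{lm:contact}
There is an operator $\cY$ with $|\la\cY\ra|\le C\eps N$ such that
\[
\big|\la\cQ(V_\eps,A,1)\ra-\la\cQ(W,A,\chi_P)\ra+i\partial_t\la\cY\ra\big|\le C\eps\big(\sE+\eps^{1/3}N\big).
\]
\end{lemma}

\begin{proof}
Let $K_*$ and $J_*$ be the smallest powers of two above $\eps^{-1/2}$ and $\eps^{-3}$. Put $B^P=\chi_P$ and $B^K=\chi_K-\chi_{K/2}$ for $P<K\le K_*$, so that $\sum_KB^K=\chi_{K_*}$. By \eqref{eq:Vbound} and \eqref{eq:apriori},
\[
|\la\cQ(V_\eps,A,1-\chi_{K_*})\ra|\le C\eps^{1/2}K_*^{-1}\sE\le C\eps\sE .
\]
Define
\[
v=V_\eps f(\cdot/\eps),\quad w=1-f(\cdot/\eps),\quad F_J=(\chi_J-\chi_{J/2})v,\quad g_J=(-2\Delta)^{-1}F_J .
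\]
In $\cQ(V_\eps,A,B^K)$ we insert the identity
\begin{equation}\label{eq:split}
V_\eps=\sum_{\lambda K<J\le J_*}(F_J+V_\eps g_J)+V_\eps\Big(w-\sum_{\lambda K<J\le J_*}g_J\Big)+(1-\chi_{J_*})v+\chi_{\lambda K}v
\end{equation}
and treat its four parts in turn.

\emph{First part.} By Lemmas \ref{lm:ref} and \ref{lm:scat}, $(F_J,A,B^K)$ is a triple of type $(J,K)$ and size at most $C\eps$. Let $\cY=\sum_{K,J}\cY_{J,K}$. Since $\sum_K\sum_{J>\lambda K}J^{-1/2}\le C$, we have $|\la\cY\ra|\le C\eps N$. The errors from Lemma \ref{lm:offshell} add up to at most
\[
C\eps^{3/2}K_*^{3/5}|\log\eps|(N\sE)^{1/2}+C\eps^2N\le C\eps\sE+C\eps^{7/5}|\log\eps|^2N .
\]

\emph{Second part.} By Lemma \ref{lm:scat} b), the bracket is $O(\eps K)$ on the support of $V_\eps$. Moreover, $\la\dG((B^K)^2)\ra\le CK^{-2}N$. By \eqref{eq:Vbound}, the sum over $K$ is at most $C\eps^{3/2}|\log\eps|(N\sE)^{1/2}$.

\emph{Third part.} Let $F=(1-\chi_{J_*})v$ and $F_y=F(\cdot-y)$. The second particle leaves with momentum at least $J_*/2$. After summation over $K$, this part is therefore
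\[
\cQ(F,A,\chi_{K_*})=\int dy\,a_y^*[\mathbf 1(|\nabla|\ge J_*/2)]\,\dG(F_yA)\,a_y[\chi_{K_*}].
\]
Lemma \ref{lm:scat} c) gives $\|\dG(F_yA)\|\le\|F_yA\|_{\tr}\le C\eps^{-1/2}$. Hence the expectation is at most $C\eps^{-1/2}J_*^{-1}N\le C\eps^2N$.

\emph{Fourth part.} Suppose first that $K>P$. The total incoming momentum is at least $K/2-K_0\ge K/4$. So both outgoing momenta are at most $4\lambda K$, and at least one of them is at least $K/8>K_0$. We split into two terms according to which one it is. In \eqref{eq:holder} we take the expectation values for that leg and for $B^K$, and the operator norm for the other two legs. By \eqref{eq:apriori},
\[
|\la\cQ(\chi_{\lambda K}v,A,B^K)\ra|\le C\eps K^{3/2}K^{-2}\sE .
\]
The sum over $K$ is at most $C\eps\sE$. For $K=P$, we replace $\chi_{\lambda P}v$ by $W$. By Lemma \ref{lm:scat} a) and \eqref{eq:holder}, this costs $C\eps^2N$.
\end{proof}

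All momenta in $\cQ(W,A,\chi_P)$ are bounded. To analyze this operator we use particle--hole fields, as in \cite{BPS}. Fix an antiunitary involution $\jmath$ of $\operatorname{Ran}p$ and set $c(h)=a(qh)+a^*(\jmath ph)$. These fields satisfy the canonical anticommutation relations, and their number operator equals $2\cN$ on $\bigwedge^N\fh$. In the decomposition $a_x[B]=a_x[Bq]+a_x[Bp]$, the first summand is an annihilator $c$ and the second is a creator $c^*$. Colons denote normal ordering with respect to $c$ and $c^*$.

Wick's theorem gives
\begin{equation}\label{eq:wick}
\cQ(W,A,\chi_P)={:}\cQ(W,A,\chi_P){:}+\dG(O)-\tfrac12\tr Op,\qquad O=U_pA+U_{Ap}\chi_P .
\end{equation}
Here the direct and exchange contractions with $W$ equal those of the contact interaction, because they involve only momentum transfers of at most $K_0+2P\le\lambda P$.

\begin{lemma}\label{lm:average}
There is an operator $\cZ$ with $|\la\cZ\ra|\le C\eps^{2/3}N$ such that
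\[
\big|\la{:}\cQ(W,A,\chi_P){:}\ra+\partial_t\la\cZ\ra\big|\le C\eps(\sE+\eta N).
\]
\end{lemma}

\begin{proof}
Let $\mathbb T=T\otimes1+1\otimes T$ and define
\[
W(s)=e^{is\mathbb T}We^{-is\mathbb T},\qquad M(s)=W(s)(A\otimes\chi_P),\qquad \cM(s)={:}\dG_2(M(s)){:}\,.
\]
The operator $M(s)$ has the form \eqref{eq:legs} with $F=W$ and legs
\[
B_1=B_2=\chi_{4\lambda P}\,e^{-isT},\qquad B_3=e^{-isT}\chi_P,\qquad B_4=e^{-isT}A .
\]
These legs are $8\lambda P$-limited and bounded uniformly in $s$. Write $A_s=e^{-isT}Ae^{isT}$ and $p_{(s)}=e^{-isT}pe^{isT}$. Conjugating \eqref{eq:wick} with the free evolution gives
\[
\begin{split}
\cM(s)&=\dG_2(M(s))-\dG(O(s))+\tfrac12\tr O(s)p,\\
O(s)&=e^{isT}\big(U_{p_{(s)}}A_s+U_{A_sp_{(s)}}\chi_P\big)e^{-isT}.
\end{split}
\]
The operator $O(s)$ is $4P$-limited with norm at most $C\eps$. With \eqref{eq:holder}, it follows that $|\la\cM(s)\ra|\le C\eps N$.

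\emph{Step 1: replacing $\cM(0)$ by an average.} By Lemma \ref{lm:ref}, $\|A^\bullet\|+\|p^\bullet\|\le C\eps$ and $\|p^\bullet\|_{\tr}\le C\eps N$. A direct computation gives
\[
\begin{split}
(\partial_t-\partial_s)M(s)+i[\mathbb T,M(s)]&=W(s)(A^\bullet\otimes\chi_P),\\
\big\|(\partial_t-\partial_s)O(s)+i[T,O(s)]\big\|&\le C\eps^2,\\
\big|(\partial_t-\partial_s)\tr O(s)p\big|&\le C\eps^2N .
\end{split}
\]
We bound $[\cV,\dG_2(M(s))]$ by Lemma \ref{lm:comm} c). We bound $[\cV,\dG(O(s))]$ by \eqref{eq:Vbound}, applied to $O(s)$ and to its adjoint. Uniformly in $s$, we obtain
\begin{equation}\label{eq:transport}
\big|(\partial_t-\partial_s)\la\cM(s)\ra\big|\le C\eps^{3/2}(N\sE)^{1/2}+C\eps^2N .
\end{equation}
Let $\theta_\tau$ be the averaging weight from Appendix \ref{app:dyn}, and define
\[
\overline\cM=\int ds\,\theta_\tau(s)\cM(s),\qquad \cZ=\int ds\,\theta_\tau(s)\int_0^sds'\,\cM(s').
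\]
Then $|\la\cZ\ra|\le C\tau\eps N=C\eps^{2/3}N$. By \eqref{eq:transport},
\[
\big|\la\cM(0)\ra+\partial_t\la\cZ\ra-\la\overline\cM\ra\big|\le C\eps^{7/6}(N\sE)^{1/2}+C\eps^{5/3}N\le C\eps(\sE+\eps^{1/3}N).
\]

\emph{Step 2: the average is small.} Splitting each leg as $B_jq+B_jp$ writes $\overline\cM$ as a sum of sixteen normally ordered terms. Fourteen of them begin with a creator $c^*$ and end with an annihilator $c$. In these we bound the two inner fields in norm and use
\[
\int dx\,\big(\|a_x[Bq]\Psi_t\|^2+\|a_x^*[Bp]\Psi_t\|^2\big)\le2\|B\|^2\la\cN\ra .
\]
Each of the fourteen terms is thus at most $C\eps\la\cN\ra$.

The other two terms consist of four creators and of four annihilators, respectively. With $\overline W=\int ds\,\theta_\tau(s)W(s)$, their coefficient tensors are the kernels of
\[
\mathsf k_1=(q\otimes q)\overline W(Ap\otimes p),\qquad \mathsf k_2=(p\otimes p)\overline W(Aq\otimes\chi_Pq).
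\]
We apply Lemma \ref{lm:odd} b) to the first term and to the adjoint of the second, with the measure $\theta_\tau(s)|W(x-y)|\,dsdxdy/(\nu\|W\|_1)$. The integrability hypothesis holds because two of the four legs contain the finite rank projection $p$. The two terms are therefore bounded by
\[
C\eps\la\cN\ra+C(\|\mathsf k_1\|_\HS+\|\mathsf k_2\|_\HS)\la\cN\ra^{1/2}.
\]
We have $\|\mathsf k_j\|_\HS^2\le C\tr\overline W^2(\gamma\otimes\Pi)$ with $\gamma=ApA$ or $\gamma=p$, and in both cases $\tr\gamma\le CN$. By momentum conservation, the partial trace of $\overline W^2(1\otimes\Pi)$ over the second particle is the Fourier multiplier
\[
m(k_1)=\nu\int d\xi\,|\hat W(\xi)|^2\int_{|k_2|\le K_0}dk_2\,\big|\hat\theta\big(2\tau\,\xi\cdot(k_1-k_2+\xi)\big)\big|^2 .
\]
For $\xi\neq0$, \eqref{eq:slab} bounds the inner integral by $C((\tau|\xi|)^{-1}+L^{-1})$. The point $\xi=0$ has measure $L^{-3}$. Since $\hat W$ is $O(\eps)$ with bounded support, $m\le C\eps^2\eta$. Hence $\|\mathsf k_j\|_\HS^2\le C\eps^2\eta N$, and $|\la\overline\cM\ra|\le C\eps(\sE+\eta N)$.
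\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
The first bound follows from \eqref{eq:Eren} and the bounds on $\la\cY\ra$ and $\la\cZ\ra$. For the second, we combine \eqref{eq:dE}, Lemma \ref{lm:contact}, \eqref{eq:wick} and Lemma \ref{lm:average}. This gives
\[
\partial_t\la\cE_\ren\ra=-\tr A^\bullet\gamma_t-\tr i(O-O^*)(\gamma_t-p)-\tfrac12\tr i(O-O^*)p+\text{error},
\]
with an error of at most $C\eps(\sE+\eta N)$. Since $[A,p]=[T,p]$,
\[
i(O-O^*)=i[U_p,A]+U_{i[T,p]}+Z,\qquad Z=iU_{Ap}(\chi_P-1)-i(\chi_P-1)U_{pA}.
\]
The range of $U_{pA}\,p$ contains only momenta up to $3K_0\le P$. Hence $Zp=pZ=0$, and $Z$ contributes at most $C\eps\la\cN\ra$. By the symmetry $\tr U_\gamma\gamma'=\tr U_{\gamma'}\gamma$, we also have $\frac12\tr i(O-O^*)p=\tr U_p\,i[T,p]$. With $\cL_t$ as in \eqref{eq:L}, we conclude that
\[
\big|\partial_t\la\cE_\ren\ra+\cL_t(\gamma_t)\big|\le C\eps(\sE+\eta N).
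\]
Lemma \ref{lm:ref} b) completes the proof.
\end{proof}

\appendix

\section{Properties of the Effective Equations}\label{app:dyn}

In momentum space, $\int dk$ means $L^{-3}\sum_{k\in(2\pi/L)\mathbb Z^3}$ on the torus and $(2\pi)^{-3}\int d^3k$ on $\R^3$. For $\xi\ne0$, $b\in\R$ and $\kappa>0$ we have
\begin{equation}\label{eq:slab}
\int dk\,\mathbf 1\big(|k|\le K_0,\ |2\xi\cdot k-b|\le\kappa\big)\le C\big(\kappa|\xi|^{-1}+L^{-1}\big).
\end{equation}
To see this, integrate first over a coordinate $k_l$ with $|\xi_l|\ge|\xi|/\sqrt3$.

We fix an even Schwartz function $\theta\ge0$ on $\R$ with $\int\theta=1$, $\theta>0$ on $[-1,1]$ and $\operatorname{supp}\hat\theta\subset[-1,1]$. The normalized square of the Fourier transform of an even bump function on $[-\frac12,\frac12]$ has these properties. We put $\theta_\sigma(s)=\sigma^{-1}\theta(s/\sigma)$.

If $\gamma$ is $K_0$-limited and $F$ is a matrix-valued function, then
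\begin{equation}\label{eq:band}
\|\varrho_\gamma\|_\infty\le C\|\gamma\|,\qquad \|\varrho_\gamma\|_2\le C\|\gamma\|_\HS,\qquad \|F\Pi\|_\HS\le C\|F\|_2 .
\end{equation}
The part of the time derivative of the excitation energy that is affine in the one-particle density is $-\cL_t$, where
\begin{equation}\label{eq:L}
\cL_t(\gamma)=\tr A^\bullet\gamma+\tr\big(i[U_p,A]+U_{i[T,p]}\big)(\gamma-p)+\tr U_p\,i[T,p].
\end{equation}

\begin{lemma}\label{lm:ref}
Let $p$ solve \eqref{eq:ref}.
\begin{enumerate}[a)]
\item We have $\|A^\bullet\|+\|p^\bullet\|\le C\eps$, $\|p^\bullet\|_\HS\le C\eps N^{1/2}$ and $\|p^\bullet\|_{\tr}\le C\eps N$.
\item There is a function $r$ satisfying \eqref{eq:r} such that, for all $0\le\gamma\le1$ with $\tr\gamma=N$,
\[
|\cL_t(\gamma)|\le C\eps\big(\tr q\gamma+r(t)N\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:band}, $\|u\|_\infty\le C\eps$ and $\|\nabla u\|_\infty\le C\eps/\tau$. Put $\tilde u=\Pi u\Pi$ and $S=i[\tilde u,T]$, so that $\|S\|\le C\eps/\tau$. Part a) follows from the identities
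\[
p^\bullet=-i[\tilde u,p],\qquad A^\bullet=-i[\tilde u,A]+S-qSq .
\]
They also show that
\[
\cL_t(\gamma)=\tr(S-qSq)\gamma+\tr D(\gamma-p)+\tr(U_p-u)\,i[T,p],
\]
where $D=i[U_p-\tilde u,A]+U_{i[T,p]}$ has norm at most $C\eps$. Define the seminorm
\[
d(\gamma)^2=\|(1-\chi_{1/\tau})\varrho_\gamma\|_2^2+\|\varrho_{[T,\gamma]}\|_2^2 .
\]
The first term of $\cL_t(\gamma)$ is at most $C\eps^{4/3}N$, and the third is at most $C\eps\,d(p)^2$. For the second we use $\tr p(1-\gamma)=\tr q\gamma$ and $\|q\gamma p\|_\HS^2\le\tr q\gamma$. These give
\[
|\tr D(\gamma-p)|\le C\eps\tr q\gamma+2\|Dp\|_\HS(\tr q\gamma)^{1/2}.
\]
Since $[u-\tilde u,A]p=(1-\Pi)uTp$, \eqref{eq:band} implies
\[
\|Dp\|_\HS\le C\eps\,d(p)+\|(1-\Pi)uTp\|_\HS .
\]
Let $\zeta$ be a smooth Fourier multiplier that vanishes for $|k|\le k_F$ and equals one for $|k|\ge k_F+1$. Then $\zeta p_0=0$ and $\|[\zeta,\tilde u]\|\le C\|\nabla u\|_\infty$. Duhamel's formula gives $\|\zeta p_t\|\le C\eps t/\tau$. Multiplication by $u$ changes momenta by at most $2/\tau\le2$, so $(1-\Pi)u=(1-\Pi)u\zeta$. It follows that $\|(1-\Pi)uTp\|_\HS\le C\eps(\eps t/\tau)N^{1/2}$. This proves the bound in b) with
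\[
r(t)=\eta+(\eps t/\tau)^2+N^{-1}d(p_t)^2 .
\]

It remains to bound the time integral of $d(p_t)^2$. We use the smoothing of densities under the free evolution, which is familiar from the theory of the Hartree equation on $\R^3$, see \cite{CHP}. Let $\gamma$ be $K_0$-limited and $\gamma_{(s)}=e^{-isT}\gamma e^{isT}$. Then
\[
\hat\varrho_{\gamma_{(s)}}(\xi)=\int dk\,e^{-is(2k\cdot\xi+|\xi|^2)}\hat\gamma(k+\xi,k).
\]
After squaring and integrating against $\theta_\sigma$, only pairs $k,k'$ with $|2\xi\cdot(k-k')|\le1/\sigma$ contribute. The Schur test and \eqref{eq:slab} give, for $\xi\ne0$,
\[
\int ds\,\theta_\sigma(s)\,|\hat\varrho_{\gamma_{(s)}}(\xi)|^2\le C\big((\sigma|\xi|)^{-1}+L^{-1}\big)\int dk\,|\hat\gamma(k+\xi,k)|^2 .
\]
We apply this to $\gamma$ for $|\xi|\ge1/\tau$. We also apply it to $[T,\gamma]$, whose kernel is bounded by $C|\xi||\hat\gamma(k+\xi,k)|$ and vanishes unless $|\xi|\le2K_0$. For $\sigma=\tau^2$ we obtain
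\[
\sigma^{-1}\int_0^\sigma d(\gamma_{(s)})^2\,ds\le C\eta\|\gamma\|_\HS^2 .
\]
By a), $\|p_{t+s}-e^{-isT}p_te^{isT}\|_\HS\le C\eps sN^{1/2}$, and by \eqref{eq:band}, $d(\gamma)\le C\|\gamma\|_\HS$. Hence the average of $d(p_{t'})^2$ over any interval of length $\sigma$ is at most $C(\eta+\eps^2\sigma^2)N\le C\eta N$. Covering $[0,t]$ by such intervals proves \eqref{eq:r}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:HF}]
Write $\omega=\omega_t$ and $\Gamma=\omega-p$. The quantity $\sE_{\mathrm{HF}}+\tr A\omega$ is the Hartree--Fock energy plus $N$, and is therefore conserved. Expanding $\omega=p+\Gamma$, we find
\[
\partial_t\sE_{\mathrm{HF}}=-\tr A^\bullet\omega-\tr U_\omega\,i[A,\omega]=-\cL_t(\omega)-\tr U_\Gamma\,i[A,\Gamma].
\]
Lemma \ref{lm:ref} b) bounds the first term. For the second, let $n_+$ and $n_-$ be the scalar densities of $q\omega q$ and $p(1-\omega)p$. Both have integral $\tr q\omega$, and $n_-\le C$. Their sum $n$ is the scalar density of $\Gamma^2=q\omega q+p(1-\omega)p$.

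For $K_0$-limited $B$, Cauchy--Schwarz gives $|\varrho_{B\Gamma}|+|\varrho_{\Gamma B}|\le C\|B\|n^{1/2}$ pointwise. Since $\Gamma=q\omega q+p(1-\omega)p+p\Gamma+\Gamma p$, we also have $|\varrho_\Gamma|\le C(n+n^{1/2})$. Therefore
\[
|\tr U_\Gamma\,i[A,\Gamma]|\le C\eps\int(n^{3/2}+n)\le C\eps\int(n_+^{5/3}+n_++n_-)\le C\eps\tr(qTq\,\omega).
\]
The last step uses the Lieb--Thirring inequality \cite{LTh}: if $0\le\gamma\le1$ has scalar density $n_\gamma$, then $\int n_\gamma^{5/3}\le C\tr T\gamma$. Its constant is uniform in $L\ge1$, because Rumin's proof \cite{Rum} only requires that $\mathbf 1(T\le b)$ have density at most $Cb^{3/2}$ for all $b>0$.
\end{proof}

\section{Basic Fock Space Estimates}\label{app:fock}

In this appendix, $\la\cdot\ra$ is the expectation in an arbitrary normalized $\Phi\in\bigwedge^N\fh$ of finite energy. We use the standard fermionic bounds $\|a(h)\|=\|h\|$ and $\|\dG(B)\|\le\|B\|_{\tr}$. If the range of $B$ contains only momenta up to $K\ge1$, then
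\[
\beta(B):=\sup_x\|a_x[B]\|\le CK^{3/2}\|B\|.
\]
For every $B$ we have $\int dx\,\|a_x[B]\Phi\|^2=\la\dG(B^*B)\ra$.

\begin{lemma}\label{lm:fock}
\begin{enumerate}[a)]
\item Let $M$ be as in \eqref{eq:legs}, and let $\{i,i'\}=\{1,2\}$ and $\{j,j'\}=\{3,4\}$. Then
\begin{equation}\label{eq:holder}
|\la\dG_2(M)\ra|\le C\|F\|_1\,\beta(B_{i'})\beta(B_{j'})\,\la\dG(B_i^*B_i)\ra^{1/2}\la\dG(B_j^*B_j)\ra^{1/2}.
\end{equation}
\item If $|h|\le1$ on the support of $V_\eps$, then
\begin{equation}\label{eq:Vbound}
|\la\cQ(V_\eps h,G,B)\ra|\le C\eps^{1/2}\beta(G)\la\cV\ra^{1/2}\la\dG(B^*B)\ra^{1/2}.
\end{equation}
\item Let $B,B'$ be Fourier multipliers of norm at most one, and let $B$ be $K$-limited with $K\ge1$. For $0\le h\in L^1(\Lambda)$,
\begin{equation}\label{eq:pair}
\int dxdy\,h(x-y)\,\|a_x[B]a_y[B']\Phi\|^2\le CK\|h\|_1\la\dG(T)\ra .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
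Parts a) and b) follow from Cauchy--Schwarz, using $\|V_\eps\|_1=\eps\|V\|_1$ in b). For c), decompose $B=\sum_R\pi_RB$, where $\pi_R=\mathbf 1(R^2\le T<4R^2)$ and $R\le CK$ runs over $1,2,4,\dots$. For each $R$, split $B'$ into its parts on $\{T<R^2\}$ and $\{T\ge R^2\}$. In each of the two resulting products, one field has norm at most $CR^{3/2}$ and the other lives on $\{T\ge R^2\}$. The fields anticommute, so we can bound the first in norm and let the second act on $\Phi$. Each product thus contributes at most $CR^{1/2}\|h\|_1^{1/2}\la\dG(T)\ra^{1/2}$ to the square root of the left side of \eqref{eq:pair}. Summing over $R$ proves the claim.
\end{proof}

The next lemma uses that the leading terms cancel in the anticommutator of two odd monomials. This observation is due to Bell \cite{Bell} and was used in \cite{CHN,Chr}.

\begin{lemma}\label{lm:odd}
Let $(X,\mu)$ be a $\sigma$-finite measure space. Let $b_j:X\to\fh$ be measurable, with $\|b_j(\xi)\|\le\beta$ and $\int|\la h,b_j\ra|^2d\mu\le\|h\|^2$ for all $h\in\fh$.
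\begin{enumerate}[a)]
\item For $\phi\in L^2(\mu)$, and with each $a^\sharp$ equal to $a$ or $a^*$,
\[
\Big\|\int d\mu\,\phi\,a^\sharp(b_1)a^\sharp(b_2)a^\sharp(b_3)\Big\|\le C\beta^2\|\phi\|_2 .
\]
\item Let $c,c^*$ satisfy the canonical anticommutation relations, with number operator $\cN_c$. Suppose that $|\phi|\le1$ and $\int\prod_{j=1}^4\|b_j\|\,d\mu<\infty$, and put $\mathsf k=\int d\mu\,\phi\,b_1\otimes\dots\otimes b_4$. Then
\[
\Big|\Big\la\int d\mu\,\phi\,c^*(b_1)c^*(b_2)c^*(b_3)c^*(b_4)\Big\ra\Big|\le C\beta^2\la\cN_c\ra+C\|\mathsf k\|\la\cN_c\ra^{1/2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
a) By density we may assume $\phi\in L^1\cap L^2$. Denote the integral by $O$ and the monomial by $O_\xi$. In $O_\xi O_{\xi'}^*$, move the three fields at $\xi$ to the right. The term without contractions is $-O_{\xi'}^*O_\xi$. Hence $\{O_\xi,O^*_{\xi'}\}$ is a finite sum of terms
\[
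\pm\kappa_1\cdots\kappa_m\,Y_{\xi'}Y'_\xi,\qquad m\in\{1,2,3\}.
\]
Here $Y_{\xi'}$ and $Y'_\xi$ are products of $3-m$ fields, and each $\kappa_l$ is a scalar product $\la b_i(\xi),b_j(\xi')\ra$ or its conjugate.

Each $\kappa_l$ is the kernel of a contraction on $L^2(\mu)$, and hence on vector-valued $L^2(\mu)$. Moreover, $|\kappa_l|\le\beta^2$ and $\int|\kappa_l|^2d\mu\le\beta^2$ in either variable. For $m\ge2$, the Schur test therefore bounds the operator with kernel $|\kappa_1\cdots\kappa_m|$ by $\beta^{2m-2}$. So every term contributes at most $\beta^4\|\phi\|_2^2$ to $\|\{O,O^*\}\|$. The claim follows from $\|O\|^2\le\|\{O,O^*\}\|$.

b) Let $(e_n)$ be an orthonormal basis of $\fh$. The operator equals $\sum_nc^*(e_n)O_n^*$, where $O_n^*=\int d\mu\,\phi\,\la e_n,b_1\ra c^*(b_2)c^*(b_3)c^*(b_4)$. Its expectation is therefore at most
\[
\la\cN_c\ra^{1/2}\Big(\sum_n\la\{O_n,O_n^*\}\ra\Big)^{1/2}.
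\]
We expand the anticommutator as in a). The sum over $n$ produces the additional factor $\la b_1(\xi),b_1(\xi')\ra$, so the Schur test applies for $m=1$ as well. For $m=1,2$, the remaining fields are normally ordered, and $\int\|c(b_j)\Phi\|^2d\mu\le\la\cN_c\ra$. These terms are thus at most $C\beta^4\la\cN_c\ra$. The six terms with $m=3$ are scalar products of $\mathsf k$ with permutations of itself, and they add up to at most $6\|\mathsf k\|^2$.
\end{proof}

For $M$ as in \eqref{eq:legs}, define
\[
\cC^{(1)}_{x'}=\int dxdy\,F(x-y)\,\overline{B_1(x,x')}\,a_y^*[B_2]a_y[B_3]a_x[B_4].
\]
Define $\cC^{(2)}$ in the same way, with the kernel of $B_2$ in place of the field $a^*_y[B_2]$. Let $\cC^{(3)}$ and $\cC^{(4)}$ be the corresponding operators for $M^*$, in which the kernels of $B_3$ and $B_4$ appear. Suppose all legs have norm at most one. Lemma \ref{lm:odd} a), with $d\mu=|F(x-y)|\,dxdy/(\nu\|F\|_1)$, then gives
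\begin{equation}\label{eq:Cnorm}
\|\cC^{(j)}_{x'}\|\le C\|F\|_1\,\|B_j(\cdot,x')\|_2\,\max_{l\ne j}\beta(B_l)^2 .
\end{equation}

\begin{lemma}\label{lm:comm}
Let $M$ be as in \eqref{eq:legs}, with $\|B_j\|\le1$ for all $j$. Put
\[
I_j^2=\int dx'dz\,V_\eps(x'-z)\,\|\cC^{(j)}_{x'}a_z\Phi\|^2 .
\]
\begin{enumerate}[a)]
\item We have $\big|\la[\cV,\dG_2(M)]-\dG_2(V_\eps M-MV_\eps)\ra\big|\le C\la\cV\ra^{1/2}\sum_{j=1}^4I_j$.
\item If $B_1$ is $K$-limited, then $|\la\dG_2(V_\eps M)\ra|\le C_K\eps^{1/2}\|F\|_2(N\la\cV\ra)^{1/2}$. If $B_4$ is $K$-limited, the same bound holds for $\dG_2(MV_\eps)$.
\item If all legs are $K$-limited, then
\[
|\la[\cV,\dG_2(M)]\ra|\le C_K\eps^{1/2}(\|F\|_1+\|F\|_2)(N\la\cV\ra)^{1/2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
a) With $V_{ij}=V_\eps(x_i-x_j)$, the operator on the left is $\sum[V_{ik}+V_{jk},M_{ij}]$, summed over distinct $i,j,k$. In second quantization,
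\[
\sum V_{ik}M_{ij}=-\int dx'dz\,V_\eps(x'-z)\,a_{x'}^*a_z^*\,\cC^{(1)}_{x'}a_z .
\]
By Cauchy--Schwarz, its expectation is at most $(2\la\cV\ra)^{1/2}I_1$. The term $V_{jk}M_{ij}$ gives $I_2$. The other two terms are adjoints of such expressions for $M^*$.

b) Cauchy--Schwarz gives $|\la\dG_2(V_\eps M)\ra|^2\le2\la\cV\ra\la\dG_2(M^*V_\eps M)\ra$. Let $\Pi'=\mathbf 1(|\nabla|\le K)$. For each $y$, the operator $\Pi'V_\eps(\cdot-y)\Pi'$ has trace at most $C_K\eps$. Hence $(B_1\otimes B_2)V_\eps(B_1\otimes B_2)^*\le C_K\eps\,\Pi'\otimes1$. With $F_y=F(\cdot-y)$, it follows that
\[
\la\dG_2(M^*V_\eps M)\ra\le C_K\eps\int dy\,\big\la a_y^*[B_3]\,\dG(B_4^*\overline{F_y}\,\Pi'F_yB_4)\,a_y[B_3]\big\ra\le C_K\eps\|F\|_2^2N .
\]
The last step uses $\|\dG(B)\|\le\|B\|_{\tr}$. The second claim is the first one applied to $M^*$.

c) By \eqref{eq:Cnorm}, $I_j^2\le C_K\|F\|_1^2\eps N$. Now combine a) and b).
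\end{proof}

\section{Properties of the Scattering Solution}\label{app:scat}

We recall from \cite[Appendix C]{LSSY} that the solution of \eqref{eq:scat} satisfies $0\le f\le1$. Let $v$, $w$, $g_J$ and $J_*$ be as in the proof of Lemma \ref{lm:contact}. On $\R^3$ we have $-2\Delta w=v$ and $V_\eps=v+V_\eps w$. On the torus, $v$ and $g_J$ are periodized, while $w$ is only evaluated on the support of $V_\eps$.

\begin{lemma}\label{lm:scat}
Let $\eps$ be small and let $1\le K\le J_*$ be a power of two.
\begin{enumerate}[a)]
\item We have $\|v\|_1=8\pi\fa\eps$, $\|v\|_2\le C\eps^{-1/2}$ and $\|\chi_Kv-8\pi\fa\eps\,\check\chi_K\|_1\le CK\eps^2$.
\item On the support of $V_\eps$, we have $|w-\sum_{K<J\le J_*}g_J|\le C\eps K$.
\item For $F=(1-\chi_{J_*})v$, we have $\sup_y\|F(\cdot-y)\Pi\|_{\tr}\le C\eps^{-1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first two claims in a) follow by scaling. The third follows from $\|\check\chi_K(\cdot-y)-\check\chi_K\|_1\le CK|y|$, since $|y|\le C\eps$ on the support of $v$.

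On $\R^3$, the function in b) is $\chi_Kw+(1-\chi_{J_*})w$, where $\hat w(k)=\hat v(k)/(2|k|^2)$. Estimating the Fourier transforms in $L^1$ bounds it by
\[
CK\|v\|_1+CJ_*^{-1/2}\|v\|_2\le C\eps K .
\]
The function $g_J$ is the convolution of $v$ with a kernel bounded by $CJ(1+J|x|)^{-4}$. On the torus, its periodic images therefore add at most $C\eps J^{-3}$ on the support of $V_\eps$, and this is summable in $J$.

For c), let $\psi$ be a fixed smooth function, supported in $\{|x|<1/2\}$, that equals one on the support of $v$. Then
\[
\|v\Pi\|_{\tr}\le\|vT^{-1}\|_\HS\|T\psi\Pi\|_\HS\le C\|v\|_2 .
\]
The same bound holds for all translates of $v$. It extends to $\chi_{J_*}v$, which is a superposition of translates with total weight $\|\check\chi_{J_*}\|_1\le C$.
\end{proof}

\end{document}
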